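\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cf}{{\rm cf}}
\newcommand{\cel}{{\rm c}}
\newcommand{\rng}{{\rm rng}}
\newcommand{\otp}{{\rm otp}}
\newcommand{\id}{{\rm id}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\Al}{{\rm Al}}
\newcommand{\Sep}{{\rm Sep}}
\newcommand{\rest}{{\restriction}}
\newcommand{\conc}{{}^\frown}
\newcommand{\ba}{{\mathbb B}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\cal A}}
\newcommand{\F}{{\cal F}}
\newcommand{\cS}{{\cal S}}
\newcommand{\QED}{\hfill$\blacksquare$\medskip}
\newcommand{\Proof}{\noindent{\sc Proof}\quad}
\newcommand{\Why}{\noindent{\em Why?}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{thema}[theorem]{Thema}
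\newtheorem{pwa}[theorem]{The Problems We Address}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{Cellularity of free products when GCH fails\\ at every singular cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Under GCH each singular cardinal yields a Boolean algebra of small
cellularity which raises the cellularity of a free product. We show that all
such examples can be removed at once:
\begin{quotation}
\noindent if {\em a supercompact cardinal is consistent,}

\noindent then {\em it is consistent with CH that every Boolean algebra $\ba$
has the $\lambda$-Knaster property for every regular
$\lambda>2^{\cel(\ba)}$, so that always
$\cel(\ba_1*\ba_2)\le\cel(\ba_1)+2^{\cel(\ba_2)}$.}
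\end{quotation}
Thus Monk's problem on free products is independent of ZFC, and two problems
of Shelah have positive answers. After adding random reals, every regular
uncountable cardinal is a precaliber of measure algebras. This solves a
problem of Fremlin.
\end{abstract}

\section{Introduction}

\begin{notation}
{\em
\begin{enumerate}
\item For an ordinal $\nu$, the least cardinal above it is $\nu^+$. For
functions on an unbounded subset of $\mu$, $f<^*g$ means that
$f(\nu)<g(\nu)$ for all large enough $\nu$ in the domain.
\item The free product of Boolean algebras is $\ba_1*\ba_2$. The cellularity
$\cel(\ba)$ is the supremum of $\aleph_0$ and the sizes of pairwise disjoint
families in $\ba$.
\item In forcing, $q\le p$ means that $q$ is stronger. $\Col(\lambda,\kappa)$
consists of the partial functions from $\lambda$ to $\kappa$ of size
$<\lambda$.
\end{enumerate}
}
\end{notation}

\begin{definition}
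{\em
Let $\lambda$ be regular and uncountable. We call $\ba$ {\em
$\lambda$-Knaster} if each $\lambda$-sequence of non-zero elements has a
subsequence of length $\lambda$ in which any two terms meet. If we can always
make any finitely many terms meet, $\lambda$ is a {\em precaliber} of $\ba$.
A {\em precaliber of measure algebras} is a precaliber of the measure algebra
of every probability space.
}
\end{definition}

The free product of a $\lambda$-cc algebra and a $\lambda$-Knaster algebra is
$\lambda$-cc. So a positive answer to the following question gives
\[\cel(\ba_1*\ba_2)\le\cel(\ba_1)+2^{\cel(\ba_2)},\leqno(*)\]
and the same inequality for products of topological spaces.

\begin{thema}
Is every $\ba$ $\lambda$-Knaster for all regular $\lambda>2^{\cel(\ba)}$?
\end{thema}

Let $\theta=\cel(\ba)$. If $\lambda$ is regular and $|\alpha|^\theta<\lambda$
for all $\alpha<\lambda$, the Erd\H{o}s--Rado relation
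$\lambda\to(\lambda,\theta^+)^2$ (see \cite{EHMR}) shows that $\ba$ is
$\lambda$-Knaster. What is left are the $\lambda\in(\mu,\mu^\theta]$ with
$\mu$ singular. Shelah \cite[4.4]{Sh575} showed that $(*)$ fails as soon as
$2^\mu=\mu^+$ for one strong limit singular $\mu$. When also
$\cf(\mu)=\aleph_0$, the same hypothesis implies that $\mu^+$ is not a
precaliber of measure algebras (see \cite{DP}, \cite[\S525]{Fr}). The issue is
whether examples of this kind exist in ZFC.

\begin{pwa}
\label{problems}
{\em
\begin{enumerate}
\item[(A)] (Monk \cite[Problem 1]{Mo}; positive under GCH by \cite{Sh575}.)
Can $\mu=\cel(\ba_1)$ be singular, $\cf(\mu)<\cel(\ba_2)<\mu$, and
$\cel(\ba_1*\ba_2)>\mu$?
\item[(B)] (Shelah \cite[6.14]{Sh575}.) For strong limit singular $\mu$, is
it consistent that the $\mu^+$-cc survives free products with
$\cf(\mu)^+$-cc algebras?
\item[(C)] (Shelah \cite[6.15]{Sh575}.) Can the $\aleph_1$-Knaster property
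imply the $\lambda$-Knaster property for all regular uncountable $\lambda$?
\item[(D)] (Fremlin; see \cite{DP}, \cite[\S525]{Fr}.) Can all regular
uncountable cardinals be precalibers of measure algebras?
\end{enumerate}
}
\end{pwa}

We settle all four relative to a supercompact cardinal (see \ref{main},
\ref{answers}, \ref{fremlin}):
\begin{quotation}
\noindent It is consistent that {\em CH holds and every $\ba$ is
$\lambda$-Knaster for all regular $\lambda>2^{\cel(\ba)}$.}

\noindent It is consistent that {\em every regular uncountable cardinal is a
precaliber of measure algebras.}
\end{quotation}

The earlier results known to us at strong limits concern one singular cardinal
and one $\lambda$. Consistency for some $\mu$ and $\lambda=\mu^+$ is announced
in \cite[4.5(2), 6.12]{Sh575}, and \cite[7.3]{Sh575} treats one instance of
(C). In \cite[4.5(3)]{Sh575} it is conjectured that all regular
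$\lambda\le 2^\mu$ above a single $\mu$ can be handled together, and the case
of all $\mu$ is mentioned as harder. Gitik and Shelah \cite{GS} computed the
density of the countable box topology on $2^{\aleph_\omega}$ in two models of
$2^{\aleph_\omega}=\aleph_{\omega+2}$. See \cite{Sh620} for further examples
from pcf theory.

We borrow several ideas. Section 1 adapts the analysis of ccc algebras in
\cite{HJS} and \cite[\S8]{Sh575}, in the language of the weak Freese--Nation
property \cite{FKS}, \cite{FS}. Descending through the cardinals below $\mu$
one at a time, as in Section 2, is in the spirit of \cite{GS}. The forcing of
Section 4 is Radin's \cite{Ra} with interleaved collapses, as in \cite{FW} and
\cite{Cu}; its analysis follows the pattern of \cite{Gi}, but we give the
proofs. The new points are the criterion of Section 2, which covers $\mu^+$
and $\mu^{++}$ together, and the preparation of Section 3, which makes it hold
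at every singular cardinal.

\section{Preliminaries: aligned sequences}

\begin{definition}
{\em
A family $\langle y_\alpha:\alpha\in X\rangle$ of functions with domain
$\theta$ is {\em aligned} if, for $\alpha,\beta\in X$ and $i,j<\theta$,
\[y_\alpha(i)=y_\beta(j)\ \Rightarrow\ y_\beta(i)=y_\beta(j).\]
$\Al(\lambda,\theta)$ says that every family
$\langle y_\alpha:\alpha<\lambda\rangle$ of functions on $\theta$ is aligned
on some $X\in[\lambda]^\lambda$.
}
\end{definition}

\begin{proposition}
\label{measure}
Let $\lambda$ be regular.
\begin{enumerate}
\item If $|\alpha|^\theta<\lambda$ for all $\alpha<\lambda$, then
$\Al(\lambda,\theta)$ holds.
\item If $\lambda>2^{\aleph_0}$ and $\Al(\lambda,\aleph_0)$ holds, then
$\lambda$ is a precaliber of measure algebras.
\end{enumerate}
\end{proposition}

\Proof 1) Thin out so that the ranges form a $\Delta$-system with root $R$ and
$y_\alpha\rest y_\alpha^{-1}[R]$ does not depend on $\alpha$.

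2) By Maharam's theorem it suffices to consider the usual measure on ${}^I2$,
$I$ infinite. Write the given elements as
$a_\alpha=\{x:x\circ y_\alpha\in D_\alpha\}$, where $y_\alpha:\omega\to I$ is
one-to-one and $D_\alpha\subseteq{}^\omega2$ is a non-null Borel set. Thin out
so that $D_\alpha=D$ and the $y_\alpha$ are aligned. Now
$y_\alpha(i)=y_\beta(j)$ implies $i=j$.

Take $n$ of the indices. Choose $s\in{}^m2$ such that $D$ has relative measure
$>1-1/n$ in $[s]$. Let $E$ be the event that $x\circ y_\alpha$ extends $s$ for
each of these $\alpha$. The demands are consistent and involve no coordinate
$y_\alpha(j)$ with $j\ge m$. So $E$ has positive measure, and each of the $n$
sets $a_\alpha$ has probability $>1-1/n$ given $E$. Hence their intersection
is not null. \QED

\begin{proposition}
\label{fn}
Assume that all singular cardinals are strong limit. Let $\ba$ be complete,
$\cel(\ba)\le\theta$ and $A\subseteq\ba$. Then there is
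$f:A\to[\ba]^{\le2^\theta}$ such that whenever $a\le b$ are in $A$, some
$c\in f(a)\cap f(b)$ satisfies $a\le c\le b$.
\end{proposition}

\Proof Every join in $\ba$ is the join of at most $\theta$ of its terms. So a
set of size $\nu\ge2$ generates a complete subalgebra of size $\le\nu^\theta$.

Call $T\subseteq\ba$ {\em thick} if, for every $\theta^+$-sequence from $T$,
some complete subalgebra included in $T$ contains $\theta^+$ of its terms.
Call $T$ {\em tame} if, for every $b\in\ba$, the set $\{a\in T:a\le b\}$ has a
cofinal subset, and the set $\{a\in T:a\ge b\}$ a coinitial subset, of size
$\le2^\theta$.

\begin{claim}
Thick sets are tame.
\end{claim}

\Why Suppose that $J=\{a\in T:a\le b\}$ has no small cofinal subset. For
$\xi<\theta^+$ choose $a_\xi\in J$ not below any member of $J$ of the form
$\bigvee_{\eta\in e}a_\eta$, $e\subseteq\xi$. Let $Z\subseteq\theta^+$ be
unbounded with all $a_\xi$, $\xi\in Z$, in a complete subalgebra included in
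$T$. Their join lies in $J$ and equals the join over a bounded part of $Z$.
This contradicts the choice of the later $a_\xi$. The other half is dual.
\medskip

The union of an increasing chain of thick sets is thick unless the length has
cofinality $\theta^+$. In that case it is the union of $\theta^+$ thick sets.
So it is always tame.

\begin{claim}
Every set of size $\nu\ge2^\theta$ is included in a thick set of size $\nu$.
\end{claim}

\Why Use induction on $\nu$. If $\nu^\theta=\nu$, take the complete subalgebra
it generates. Otherwise $\nu>2^\theta$. Also $\cf(\nu)\ne\theta^+$, since a
strong limit of that cofinality satisfies $\nu^\theta=\nu$. Now cover the set
by an increasing $\cf(\nu)$-chain of thick sets of size $<\nu$.
\medskip

We prove the proposition by induction on $\nu=|A|$. If $\nu\le2^\theta$, let
$f(a)=A$. Otherwise cover $A$ by an increasing continuous chain
$\langle T_i:i<\cf(\nu)\rangle$ of sets of size $<\nu$, with $T_0=\emptyset$
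and each $T_{i+1}$ thick. All $T_i$ are tame. Let $f_i$ work for $T_{i+1}$.
For $b\in T_{i+1}\setminus T_i$, let $U(b)\subseteq T_i$ be the union of the
two sets given by tameness, and put recursively
\[f(b)=f_i(b)\cup\bigcup\{f(a):a\in U(b)\}.\]
We check the requirement for $a\le b$ in $T_{i+1}$ by induction on $i$. If
neither is in $T_i$, use $f_i$. If only $a$ is in $T_i$, choose $a'\in U(b)$
with $a\le a'\le b$ and apply the inductive hypothesis to $a\le a'$. The case
in which only $b$ is in $T_i$ is symmetric. \QED

\begin{conclusion}
\label{knaster}
Assume that all singular cardinals are strong limit, $\lambda>2^{2^\theta}$ is
regular and $\Al(\lambda,2^\theta)$ holds. If $\cel(\ba)\le\theta$, then $\ba$
is $\lambda$-Knaster.
\end{conclusion}

\Proof We may assume that $\ba$ is complete. Let $f$ be as in \ref{fn} for
$A=\ba$. Given non-zero $a_\alpha$ for $\alpha<\lambda$, let $y_\alpha$ map
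$2^\theta$ onto $f(a_\alpha)\cup f(-a_\alpha)$. Thin out so that the
$y_\alpha$ are aligned and $\{i:a_\alpha\le y_\alpha(i)\}$ is constant. If
$a_\alpha\le-a_\beta$, there are $i,j$ with
$a_\alpha\le y_\alpha(i)=y_\beta(j)\le-a_\beta$. Then
$a_\beta\le y_\beta(i)=y_\beta(j)\le-a_\beta$, which is absurd. \QED

\begin{definition}
{\em
$\Sep(\lambda,\mu)$ says: if $\theta<\mu$ and $Y_\alpha\in[\mu]^{\le\theta}$
for $\alpha<\lambda$, then there are $\chi<\mu$ and $\Phi:\mu\to\chi$ such
that $\Phi\rest Y_\alpha$ is one-to-one for $\lambda$ many $\alpha$.
}
\end{definition}

\begin{proposition}
\label{sepal}
Let $\mu$ be strong limit singular and $\lambda\in(\mu,2^\mu]$ regular. Then
$\Sep(\lambda,\mu)$ implies $\Al(\lambda,\theta)$ for all $\theta<\mu$.
\end{proposition}

\Proof We may assume that all $y_\alpha(i)$ are in ${}^\mu2$. Let
$\langle\mu_l:l<\cf(\mu)\rangle$ be cofinal in $\mu$. Apply $\Sep$ to the sets
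$\{y_\alpha(i)\rest\mu_l:i<\theta,\ l<\cf(\mu)\}$, which lie in a set of size
$\mu$. Keep only the $\alpha$ for which $\Phi$ is one-to-one on this set. As
$\mu$ is strong limit, we may also assume that
$\Phi(y_\alpha(i)\rest\mu_l)$ never depends on $\alpha$. If
$y_\alpha(i)=y_\beta(j)$, then for every $l$
\[\Phi(y_\beta(i)\rest\mu_l)=\Phi(y_\alpha(i)\rest\mu_l)
=\Phi(y_\beta(j)\rest\mu_l).\]
So $y_\beta(i)=y_\beta(j)$. \QED

\section{Separating small sets below a singular cardinal}

\begin{hypothesis}
\label{hyp}
{\em
The cardinal $\mu$ is strong limit singular, with no weakly inaccessible
cardinal below it. The set $C\subseteq\mu$ is such that the pairs
$\{\nu^+,\nu^{++}\}$, $\nu\in C$, partition the successor cardinals in
$(\aleph_1,\mu)$. Below, $\nu$ ranges over $C$. Further:
\begin{description}
\item[(H1)] $\langle f_\alpha:\alpha<\mu^+\rangle$ is $<^*$-increasing and
cofinal in $\prod_\nu\nu^+$.
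\item[(H2)] Any $\mu^+$ members of $\prod_\nu\nu^{++}$ have a $<^*$-bound in
this product.
\item[(H3)] For each $\nu$ there are $k^\nu_x:\nu^+\to|\nu|$ ($x<\nu^{++}$),
any two of which agree only on a bounded set.
\item[(H4)] For every $\varphi:\mu^+\to\mu^+$ there are
$\varphi_\nu:\nu^+\to\nu^+$ such that, for each $\alpha<\mu^+$, we have
$\varphi_\nu(f_\alpha(\nu))\ge f_{\varphi(\alpha)}(\nu)$ for all large $\nu$.
\item[(H5)] For every regular uncountable $\varrho<\mu$ there are a stationary
$S\subseteq\mu^+$ and increasing cofinal maps $e_\alpha:\varrho\to\alpha$
($\alpha\in S$) such that:
\begin{description}
\item[(i)] for each $\delta<\mu^+$, at most $\mu$ functions of the form
$e_\alpha\rest j$, $j<\varrho$, have range included in $\delta$;
\item[(ii)] for each $\alpha\in S$ and all large $\nu$, the sequence
$\langle f_{e_\alpha(j)}(\nu):j<\varrho\rangle$ increases to $f_\alpha(\nu)$.
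\end{description}
\end{description}
}
\end{hypothesis}

\noindent{\bf Explanation:}\quad We want to press a small set down from each
cardinal to a smaller one without collisions. For $\mu^{++}$ many sets, (H1)
and (H3) give $\mu^+$ ways of doing this which suffice for all of them. For
$\mu^+$ many sets, we pass $\nu^{++}$ by (H2), and $\nu^+$ by (H4) and Fodor's
lemma. Infinitely many steps are needed, and (H5) lets us make all their
choices at once.

\begin{definition}
{\em
For each singular $\sigma\le\mu$ fix an increasing sequence
$\langle\sigma_l:l<\cf(\sigma)\rangle$ of uncountable cardinals cofinal in
$\sigma$. Let $\Omega$ be the set of pairs $(\sigma,x)$ with $\sigma\le\mu$ an
infinite cardinal and $x<\sigma$. For $Z\subseteq\Omega$ put
$Z_\sigma=\{x:(\sigma,x)\in Z\}$.
\begin{enumerate}
\item A {\em reduction} $g$ consists of functions $g_{\tau^+}:\tau^+\to\tau$
for the cardinals $\tau\in[\aleph_1,\mu)$. It {\em separates $Z$ above $\chi$}
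if $g_\sigma\rest Z_\sigma$ is one-to-one for all successor cardinals
$\sigma\in(\chi,\mu)$. It {\em separates} $Z$ if this holds for some
uncountable $\chi<\mu$.
\item If $\sigma=\tau^+>\aleph_1$, the {\em $g$-child} of $(\sigma,x)$ is
$(\tau,g_\sigma(x))$. If $\sigma$ is singular and $l$ is least with
$x<\sigma_l$, its $g$-children are $(\cf(\sigma),l)$ and $(\sigma_l,x)$.
\item Given $Y\subseteq\mu$ and reductions $\bar g=\langle g^i:i<\theta\rangle$,
let $Y^i\subseteq\Omega$ consist of $\{\mu\}\times Y$ and, for all $i'<i$, the
members of $Y^{i'}$ and their $g^{i'}$-children. We call $\bar g$ {\em
adequate} for $Y$ if each $g^i$ separates $Y^i$.
\end{enumerate}
}
\end{definition}

Note that $Y^i$ depends only on $Y$ and $\bar g\rest i$, and that
$|Y|\le\theta$ implies $|Y^i|\le\theta$.

\begin{lemma}
\label{descent}
Let $\cf(\mu)<\theta<\mu$ and let $\bar g$ be a $\theta$-sequence of
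reductions. There are fewer than $\mu$ functions $\Phi$ on $\mu$, each with
range of size $<\mu$, such that every $Y$ for which $\bar g$ is adequate is
mapped one-to-one by one of them.
\end{lemma}

\Proof Let $\chi$ be one of the $\mu_l$, and let $i_0<i_1<\dots<\theta$. Define
$\Phi_n(\sigma,x)$, for all $n<\omega$, by recursion on $\sigma$:
\[\Phi_n(\sigma,x)=\left\{\begin{array}{ll}
x&\mbox{if }\sigma\le\chi,\\
\Phi_{n+1}(\tau,g^{i_n}_\sigma(x))&\mbox{if }\sigma=\tau^+>\chi,\\
\langle\Phi_{n+1}(\cf(\sigma),l),\Phi_{n+1}(\sigma_l,x)\rangle&
\mbox{if $\sigma>\chi$ is singular.}
\end{array}\right.\]
In the last line $l$ is least with $x<\sigma_l$. All values lie in the closure
of $\chi$ under ordered pairs. Put $\Phi(x)=\Phi_0(\mu,x)$. We have defined at
most $\theta^{\aleph_0}<\mu$ functions $\Phi$.

Let $\bar g$ be adequate for $Y$. Since $\theta>\cf(\mu)$, we can choose $\chi$
and the $i_n$ so that each $g^{i_n}$ separates $Y^{i_n}$ above $\chi$. By
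induction on $\sigma$, for all $n$ the map $\Phi_n(\sigma,\cdot)$ is
one-to-one on $(Y^{i_n})_\sigma$. Indeed, the $g^{i_n}$-children of members of
$Y^{i_n}$ lie in $Y^{i_{n+1}}$. In the successor case distinct points have
distinct children. In the singular case, two points with different $l$ are
told apart by the first coordinate, and two with the same $l$ by the second.
Finally $Y\subseteq(Y^{i_0})_\mu$. \QED

\begin{theorem}
\label{criterion}
Under Hypothesis \ref{hyp}, both $\Sep(\mu^+,\mu)$ and $\Sep(\mu^{++},\mu)$
hold.
\end{theorem}

\Proof We are given sets $Y_\alpha\in[\mu]^{\le\theta}$, and may assume
$\theta>\cf(\mu)$. By \ref{descent} it is enough to find one $\bar g$ which is
adequate for $\mu^+$, respectively $\mu^{++}$, of them.

Apply (H5) with $\varrho=\theta^+$. Let $\A$ be the set of sequences of length
$\le\theta$ whose range is included in $\rng(e_\alpha)$ for some $\alpha\in S$.
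Such a sequence with range in $\delta$ has the form $(e_\alpha\rest j)\circ J$,
where $e_\alpha\rest j$ has range in $\delta$. There are fewer than $\mu$
possible $J$. Hence
\begin{description}
\item[$(\oplus)$] for each $\delta<\mu^+$, at most $\mu$ members of $\A$ have
range in $\delta$. In particular $|\A|\le\mu^+$.
\end{description}

\noindent{\bf Case 1:} $\mu^{++}$ many sets. For $\gamma<\mu^+$ define a
reduction $g^\gamma$ by
\[g^\gamma_\sigma(x)=k^\nu_x(f_\gamma(\nu))\qquad\mbox{for }
\sigma\in\{\nu^+,\nu^{++}\},\ x<\sigma.\]
Let $Z\in[\Omega]^{\le\theta}$. For $\nu\ge\theta$, the functions $k^\nu_x$
with $x\in Z_{\nu^+}\cup Z_{\nu^{++}}$ take pairwise different values beyond
some $t(\nu)<\nu^+$. So by (H1), $g^\gamma$ separates $Z$ for all large
$\gamma$.

Fix $Y\in[\mu]^{\le\theta}$. For $\bar\gamma\in\A$ of length $i<\theta$,
compute $Y^i$ from $\langle g^{\gamma_{i'}}:i'<i\rangle$, and choose
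$\psi(\bar\gamma)<\mu^+$ so that $g^\gamma$ separates it for all
$\gamma\ge\psi(\bar\gamma)$. By $(\oplus)$ there is $\alpha\in S$ such that
$\psi(\bar\gamma)<\alpha$ whenever $\bar\gamma$ is bounded in $\alpha$. We can
then choose $\gamma_i\in\rng(e_\alpha)$ above $\psi(\bar\gamma\rest i)$ by
recursion on $i<\theta$. We obtain $\bar\gamma\in\A$ such that
$\langle g^{\gamma_i}:i<\theta\rangle$ is adequate for $Y$. As
$|\A|\le\mu^+$, one $\bar\gamma$ serves $\mu^{++}$ of the $Y_\alpha$.
\medskip

\noindent{\bf Case 2:} $\mu^+$ many sets. Re-index them by $S$.

\begin{claim}
Let $Z^\alpha\in[\Omega]^{\le\theta}$ for $\alpha\in S$. There are reductions
$g^\gamma$ ($\gamma<\mu^+$) such that each $Z^\alpha$ is separated by
$g^\gamma$ for some $\gamma\in\rng(e_\alpha)$.
\end{claim}

\Why By (H2) there is $b\in\prod_\nu\nu^{++}$ such that, for each $\alpha$,
$Z^\alpha_{\nu^{++}}\subseteq b(\nu)$ for large $\nu$. For all $\gamma$, let
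$g^\gamma_{\nu^{++}}$ be one-to-one on $b(\nu)$.

By (H1) choose $\varphi(\alpha)$ with
$Z^\alpha_{\nu^+}\subseteq f_{\varphi(\alpha)}(\nu)$ for large $\nu$, and take
$\varphi_\nu$ from (H4). The ordinals closed under $\varphi_\nu$ form a club of
$\nu^+$ containing $0$. It cuts $\nu^+$ into intervals $[\delta,\delta')$ of
size $\le|\nu|$. Split $|\nu|$ into two parts of size $|\nu|$. Let
$g^\gamma_{\nu^+}$ map $f_\gamma(\nu)$ one-to-one into the first part, and each
set $[\delta,\delta')\setminus f_\gamma(\nu)$ one-to-one into the second.

Fix $\alpha\in S$. For large $\nu$, the interval $[\delta,\delta')$ containing
$f_\alpha(\nu)$ has $\delta'>f_{\varphi(\alpha)}(\nu)$. So it includes
$Z^\alpha_{\nu^+}\setminus f_\alpha(\nu)$. By (H5)(ii) and
$|Z^\alpha|<\varrho$, there is a single $\gamma\in\rng(e_\alpha)$ with
$Z^\alpha_{\nu^+}\cap f_\alpha(\nu)\subseteq f_\gamma(\nu)$ for all large
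$\nu$. This $g^\gamma$ separates $Z^\alpha$.
\medskip

Now proceed by recursion on $i<\theta$. At stage $i$, compute $Y^i_\alpha$ from
$\langle g^{i',\gamma^\alpha_{i'}}:i'<i\rangle$ and apply the claim to
$\langle Y^i_\alpha:\alpha\in S\rangle$. This gives reductions $g^{i,\gamma}$
and ordinals $\gamma^\alpha_i\in\rng(e_\alpha)$ such that
$g^{i,\gamma^\alpha_i}$ separates $Y^i_\alpha$. The sequence
$\langle\gamma^\alpha_i:i<\theta\rangle$ belongs to $\A$ and is bounded in
$\alpha$. By Fodor's lemma and $(\oplus)$ it equals a fixed $\bar\gamma$ for
$\mu^+$ many $\alpha$. The sequence $\langle g^{i,\gamma_i}:i<\theta\rangle$ is
adequate for all these $Y_\alpha$. \QED

\section{Getting prepared cardinals}

For inaccessible $\kappa$ we now write $f_\alpha$ ($\alpha<\kappa^+$) for the
canonical functions. That is, $f_\alpha(\nu)$ is the order type of the image of
$\nu$ under a fixed map of $\kappa$ onto $\alpha$, and $f_0=0$. Each is unique
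modulo clubs, $f_\alpha(\nu)<\nu^+$ for infinite $\nu$, and $\alpha<\beta$
implies $f_\alpha<f_\beta$ on a club. In the ultrapower by any normal measure,
$f_\alpha$ represents $\alpha$.

\begin{definition}
{\em
An inaccessible cardinal $\kappa$ is {\em prepared} if:
\begin{description}
\item[(P1)] $2^\kappa\le\kappa^{++}$;
\item[(P2)] there are $\kappa^{++}$ functions from $\kappa^+$ to $\kappa$, any
two of which agree only on a bounded set;
\item[(P3)] for every sequence $\bar F=\langle F_\alpha:\alpha<\kappa^+\rangle$
of functions from $\kappa$ to $V_\kappa$ there is
$F:\kappa\times\kappa\to V_\kappa$ such that, for each $\alpha$, the equality
$F(\nu,f_\alpha(\nu))=F_\alpha(\nu)$ holds for all inaccessible $\nu$ in some
club.
\end{description}
}
\end{definition}

\begin{proposition}
\label{prep}
If a supercompact cardinal is consistent, then so is CH together with a
prepared supercompact cardinal.
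\end{proposition}

\Proof Force GCH and then apply Laver's preparation \cite{La}. So we may assume
that CH holds, $2^\kappa=\kappa^+$, $2^{\kappa^+}=\kappa^{++}$, and $\kappa$
remains supercompact after any $\kappa$-directed closed forcing. All the
forcing notions in this proof are $\kappa$-directed closed.

First force with the functions $p:a_p\times\delta_p\to\kappa$, where
$a_p\in[\kappa^{++}]^{\le\kappa}$ and $\delta_p<\kappa^+$. Here $q\le p$ if
$q\supseteq p$ and $q(\cdot,\zeta)$ is one-to-one on $a_p$ for all
$\zeta\in[\delta_p,\delta_q)$. This forcing is $\kappa^+$-directed closed, and
$\kappa^{++}$-cc by the $\Delta$-system lemma. It gives (P2) and preserves our
cardinal arithmetic.

Next, for $\bar F$ as in (P3), let ${\mathbb Q}_{\bar F}$ consist of the tuples
$(c,F,a,E)$ such that:
\begin{itemize}
\item $c$ is a closed bounded subset of $\kappa$, and $F\in V_\kappa$ is a
partial function on $c\times\kappa$;
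\item $a\in[\kappa^+]^{<\kappa}$, $E\subseteq\kappa$ is a club, and
$\alpha\mapsto f_\alpha(\nu)$ is one-to-one on $a$ for each $\nu\in E$.
\end{itemize}
Call $(c,F)$ the {\em stem}. We let $(c',F',a',E')\le(c,F,a,E)$ if $c'$
end-extends $c$, $c'\setminus c\subseteq E$, $F'\rest(c\times\kappa)=F$,
$a'\supseteq a$, $E'\subseteq E$, and
\[F'(\nu,f_\alpha(\nu))=F_\alpha(\nu)\quad\mbox{for all $\alpha\in a$ and all
inaccessible }\nu\in c'\setminus c.\]
Any $\alpha$ can be added to $a$, and $c$ can be extended arbitrarily far. So
the forcing adds a function as in (P3) for $\bar F$. Conditions with equal
stems are compatible.

A directed family of size $<\kappa$ has a lower bound. Take the unions of the
first three coordinates and the intersection of the clubs. If $\nu=\sup c$ is
not attained, it belongs to all the clubs, and we add it to $c$. If moreover
$\nu$ is inaccessible, we define $F(\nu,f_\alpha(\nu))=F_\alpha(\nu)$ for
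$\alpha\in a$; there is no conflict, by directedness. For a decreasing
$\omega$-sequence this last step does not occur, so the stem of the bound is
determined by the stems of its terms.

Iterate these forcing notions with supports of size $<\kappa$ for
$\kappa^{++}$ steps. Given $p_0$, use $\kappa$-closure to choose
$p_{n+1}\le p_n$ such that $p_{n+1}\rest\zeta$ decides the stem of
$p_n(\zeta)$ for every $\zeta$ in the support of $p_n$. The coordinatewise
bound $p$ just described is such that $p\rest\zeta$ decides the stem of
$p(\zeta)$ throughout its support. Among $\kappa^+$ conditions of this kind,
two have the same stems on the intersection of their supports, by the
$\Delta$-system lemma. These two are compatible. So the iteration is
$\kappa^+$-cc. It preserves cardinals and $2^{\kappa^+}=\kappa^{++}$, and the
usual bookkeeping lets us treat every $\bar F$ of the final model. \QED

\begin{definition}
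{\em
We define {\em nodes} $w=(\kappa_w,K_w,\langle U^w_\xi:\xi<\ell_w\rangle)$ by
recursion on $\kappa_w$. Let $\kappa$ be inaccessible, and let
$W_\kappa\subseteq V_\kappa$ be the set of nodes $v$ with $\kappa_v<\kappa$ and
$\ell_v<\kappa_v^+$.
\begin{enumerate}
\item An ultrafilter $U$ on $W_\kappa$ is {\em normal} if it is
$\kappa$-complete and $[v\mapsto\kappa_v]_U=\kappa$. (Ultrapowers are
identified with their transitive collapses.) {\em Almost all $v$} means
$U$-almost all $v$ for every normal $U$.
\item A {\em guide} at $\kappa$ is a set $K$ of functions $h$ on $W_\kappa$,
with $h(v)\in\Col(\kappa_v^{++},\kappa)$, such that:
\begin{description}
\item[(K1)] given $h_i\in K$ for $i<\kappa$, there is $h\in K$ such that, for
each $i$, $h(v)\supseteq h_i(v)$ for almost all $v$;
\item[(K2)] given dense open sets $D_v\subseteq\Col(\kappa_v^{++},\kappa)$,
there is $h\in K$ with $h(v)\in D_v$ for almost all $v$.
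\end{description}
\item A triple $w$ as above with $\kappa_w=\kappa$ is a node if $\kappa$ is
prepared, $K_w$ is a guide at $\kappa$, $\ell_w\le\kappa^+$, and each $U^w_\xi$
is a normal ultrafilter on $W_\kappa$ with
\[[\id]_{U^w_\xi}=w\rest\xi:=(\kappa,K_w,\langle U^w_\eta:\eta<\xi\rangle).\]
We call the $U^w_\xi$ the {\em measures} of $w$. We let $\F_w$ be the family of
subsets of $W_\kappa$ which belong to all of them; so $\emptyset\in\F_w$ if
$\ell_w=0$.
\end{enumerate}
}
\end{definition}

Let $U$ be normal, with ultrapower map $j:V\to N$. Then
$V_{\kappa+1}\subseteq N$, $j(X)\cap V_\kappa=X$ for $X\subseteq V_\kappa$, and
$[v\mapsto f_\alpha(\kappa_v)]_U=\alpha$. If $A_x\in U$ for $x\in V_\kappa$,
then $\{v:(\forall x\in V_{\kappa_v})(v\in A_x)\}\in U$.

\begin{proposition}
\label{nodes}
Let $\kappa$ be prepared.
\begin{enumerate}
\item Given $F_\alpha:W_\kappa\to V_\kappa$ for $\alpha<\kappa^+$, there is a
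function $F$ on $W_\kappa$, with each $F(v)$ a $\kappa_v^+$-sequence, such that
$[F]_U=\langle[F_\alpha]_U:\alpha<\kappa^+\rangle$ for every normal $U$.
\item There is a guide at $\kappa$.
\item If $\kappa$ is supercompact, there is a node $u$ with $\kappa_u=\kappa$
and $\ell_u=\kappa^+$.
\end{enumerate}
\end{proposition}

\Proof 1) Apply (P3) to the functions
$\nu\mapsto F_\alpha\rest\{v:\kappa_v=\nu\}$, obtaining $F'$. Let
$F(v)=\langle F'(\kappa_v,\zeta)(v):\zeta<\kappa_v^+\rangle$, with $\emptyset$
for undefined terms. Then $F(v)(f_\alpha(\kappa_v))=F_\alpha(v)$ for almost all
$v$.

2) By (P1) we can list the sequences $\langle D_v:v\in W_\kappa\rangle$ of
dense open sets in length $\kappa^{++}$. We choose $h_\zeta$ for
$\zeta<\kappa^{++}$, increasing under inclusion almost everywhere. At a stage
$\zeta>0$, list the earlier functions in length $\kappa^+$, allowing
repetitions, and take $F$ from (1). Let $h(v)=\bigcup\rng(F(v))$ if this is in
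$\Col(\kappa_v^{++},\kappa)$, and $\emptyset$ otherwise. In each normal
ultrapower, $[F]$ lists a chain of at most $\kappa^+$ conditions, so its union
is a condition. Thus $h$ extends each earlier function almost everywhere. At
stage $0$ let $h(v)=\emptyset$. Let $h_\zeta(v)$ extend $h(v)$ into the $v$-th
set of the $\zeta$-th sequence. Then $\{h_\zeta:\zeta<\kappa^{++}\}$ is a
guide.

3) Let $j:V\to M$ have critical point $\kappa$, with $M$ closed under
$\kappa^{++}$-sequences. Fix a guide $K_u$. Suppose that $\xi<\kappa^+$ and the
node $u\rest\xi$ has been defined. By (P1) and the closure of $M$, it is a node
in $M$ too. So $U^u_\xi=\{X\subseteq W_\kappa:u\rest\xi\in j(X)\}$ is a normal
ultrafilter. Let $k:N\to M$ be the factor map from its ultrapower, so that
$k([\id])=u\rest\xi$. The map $k$ fixes every ordinal $\le\kappa^+$ and every
member of $V_{\kappa+1}$. Hence it fixes every subset of $V_{\kappa+1}$ lying
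in $N$. Therefore it fixes $[\id]$, and $[\id]=u\rest\xi$. \QED

\section{The forcing}

Throughout this section $w$ is a node.

\begin{definition}
{\em
A {\em promise} at $w$ is a pair $\pi=(A,h)\in\F_w\times K_w$ such that, for
each $v\in A$,
\[\pi\rest v:=(A\cap W_{\kappa_v},\,h\rest W_{\kappa_v})\in\F_v\times K_v.\]
Then $\pi\rest v$ is a promise at $v$. Put also $\pi\rest w=\pi$. We write
$(A',h')\le(A,h)$ if $A'\subseteq A$ and $h'(v)\supseteq h(v)$ for all
$v\in A'$.
}
\end{definition}

Let $(A,h)\in\F_w\times K_w$. Since $[\id]=w\rest\xi$ in the $\xi$-th
ultrapower, the set of $v\in A$ satisfying the displayed requirement is in
$\F_w$. Repeating this $\omega$ times and intersecting, we find $A'\subseteq A$
such that $(A',h)$ is a promise. Together with (K1) and normality this gives:
\begin{itemize}
\item any fewer than $\kappa_w$ promises at $w$ have a lower bound;
\item given promises $(A_x,h_x)$ indexed by members of $V_{\kappa_w}$, there is
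a promise $(A,h)$ which is {\em diagonal} for them: if $v\in A$ and
$x\in V_{\kappa_v}$, then $v\in A_x$ and $h(v)\supseteq h_x(v)$.
\end{itemize}

\begin{definition}
{\em
Let $\lambda<\kappa_w$ be regular and uncountable. A condition in
$\R(\lambda,w)$ is a sequence of {\em blocks}
$p=\langle(w_i,c_i,\pi_i):i\le n\rangle$ such that:
\begin{itemize}
\item $w_n=w$, $w_i\in W_{\kappa_{w_{i+1}}}$ for $i<n$, and
$\lambda<\kappa_{w_0}$;
\item $\pi_i$ is a promise at $w_i$;
\item $c_0\in\Col(\lambda,\kappa_{w_0})$ and
$c_{i+1}\in\Col(\kappa_{w_i}^{++},\kappa_{w_{i+1}})$.
\end{itemize}
Its {\em skeleton} is
$\langle c_0,w_0,c_1,\dots,w_{n-1},c_n\rangle\in V_{\kappa_w}$.

Let $r=\langle(v_l,d_l,\rho_l):l\le m\rangle$ be another condition. For
$l\le m$ let $i=i(l)$ be least with $\kappa_{v_l}\le\kappa_{w_i}$, and write
$\pi_i=(A_i,h_i)$. We say that $r$ {\em follows} $p$ if every $w_i$ is among
the $v_l$ and, for every $l$:
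\begin{itemize}
\item $v_l=w_i$ or $v_l\in A_i$;
\item $d_l\supseteq c_i$ if $l=0$ or $i(l-1)<i$, and
$d_l\supseteq h_i(v_{l-1})$ otherwise.
\end{itemize}
We put $r\le p$ if in addition $\rho_l\le\pi_{i(l)}\rest v_l$ for all $l$. The
extension is {\em direct}, written $r\le^*p$, if $m=n$.
}
\end{definition}

The following facts are immediate from the definition.
\begin{description}
\item[(a)] If $r$ follows $p$, then $r$ and $p$ are compatible: strengthen each
$\rho_l$ below $\pi_{i(l)}\rest v_l$. In particular, conditions with equal
skeletons are compatible. So $\R(\lambda,w)$ is $\kappa_w^+$-cc. By (P1) its
size is at most $\kappa_w^{++}$.
\item[(b)] Let $(w',c,\pi)$ be a block of $p$, $\pi=(A,h)$. For every $v\in A$
with $\kappa_v$ large enough below $\kappa_{w'}$, we can {\em insert} $v$:
replacing the block by $(v,c,\pi\rest v),(w',h(v),\pi)$ gives an extension of
$p$.
\item[(c)] If $v\ne w$ is a node of $p$, write $p=p'\conc p''$ with $p'$ ending
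at $v$. Below $p$ the forcing is the product of $\R(\lambda,v)$ below $p'$ and
$\R(\kappa_v^{++},w)$ below $p''$.
\item[(d)] On conditions with one block, $\le^*$ is $\lambda$-closed.
\end{description}

A set $\cS$ of skeletons of $\R(\lambda,w)$ is {\em open} if it is closed under
enlarging the collapsing conditions. Let $\cS'$ be the set of skeletons $s$
such that, for some $\xi<\ell_w$ and $h\in K_w$,
\[\{v:s\conc\langle v,h(v)\rangle\in\cS\}\in U^w_\xi.\]
If $\cS$ is open then so is $\cS'$.

\begin{lemma}
\label{homog}
Let $\cS_x$ be open sets indexed by members of $V_{\kappa_w}$. There is a
promise $(A,h)$ at $w$ such that, if $v\in A$, $x\in V_{\kappa_v}$,
$d\supseteq h(v)$ and $s\conc\langle v,d\rangle\in\cS_x$, then $s\in\cS'_x$.
\end{lemma}

\Proof Let $D_v$ be the set of $d\in\Col(\kappa_v^{++},\kappa_w)$ such that,
for all $s,x\in V_{\kappa_v}$, either $s\conc\langle v,d\rangle\in\cS_x$ or
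this fails for all extensions of $d$. As $|V_{\kappa_v}|=\kappa_v$, the set
$D_v$ is dense open. Take $h$ from (K2). For $s\notin\cS'_x$, the set
$A_{s,x}=\{v:s\conc\langle v,h(v)\rangle\notin\cS_x\}$ is in $\F_w$. Choose $A$
inside their diagonal intersection and inside $\{v:h(v)\in D_v\}$. \QED

\begin{lemma}
\label{prikry}
Let $p\in\R(\lambda,w)$ have one block, and let $\delta<\kappa_w$. Any name for
a member of the ground model's $V_\delta$ is decided by a direct extension of
$p$. By {\bf (d)}, the same holds for a name for a sequence of length
$<\lambda$ of such members.
\end{lemma}

\Proof Let $\dot x$ be the name. For $z\in V_\delta$, let $\cS_z$ be the open
set of skeletons of conditions which force $\dot x=z$.

\begin{claim}
$\cS'_z\subseteq\cS_z$.
\end{claim}

\Why Let $X=\{v:s\conc\langle v,h(v)\rangle\in\cS_z\}\in U^w_\xi$, and let $c$
be the last term of $s$. For $v\in X$ choose a witness
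\[q_v=t_v\conc\langle(v,c,\pi_v),(w,h(v),\pi^v)\rangle\Vdash\dot x=z.\]
There are fewer than $\kappa_w$ possibilities for $t_v$, so by shrinking $X$ we
may assume that $t_v=t$. In the ultrapower by $U^w_\xi$, the function
$v\mapsto\pi_v$ represents a promise $(B,g)$ at $w\rest\xi$. Shrinking $X$
again, we may assume that $\pi_v=(B\cap W_{\kappa_v},g\rest W_{\kappa_v})$ for
$v\in X$. Let
\[Z=\{v:X\cap W_{\kappa_v}\mbox{ belongs to some measure of }v\}.\]
We have $B\in U^w_\eta$ for $\eta<\xi$, and $Z\in U^w_\eta$ for $\eta>\xi$. So
$B\cup X\cup Z\in\F_w$. Choose a promise $(A^*,h^*)$ which is diagonal for
$\langle\pi^v:v\in X\rangle$, with $A^*\subseteq B\cup X\cup Z$ and
$h^*(v)\supseteq h(v)\cup g(v)$ for $v\in A^*$. Let
$q=t\conc\langle(w,c,(A^*,h^*))\rangle$; its skeleton is $s$.

Suppose that $r\le q$. Among the nodes of $r$ after those of $t$, let $v'$ be
the first which is not in $B$. If $v'\in X$, put $v=v'$. Otherwise $v'\in Z$ or
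$v'=w$. In both cases $X\cap W_{\kappa_{v'}}$ is in a measure of $v'$, so we
can extend $r$ by inserting some $v\in X$ just before $v'$.

Now $r$ follows $q_v$. For the nodes between $t$ and $v$ this holds because
they are in $B$ and $h^*$ extends $g$. The collapsing condition after $v$
extends $h^*(v)\supseteq h(v)$. For the later nodes it holds by diagonality.
Thus every extension of $q$ is compatible with some $q_v$, and
$q\Vdash\dot x=z$.
\medskip

Strengthen the promise of $p$ so that it is as in \ref{homog} for the $\cS_z$
and contains only nodes $v$ with $\kappa_v>\delta$. Take an extension forcing
$\dot x=z$ for some $z$, with skeleton
$\langle d_0,v_0,\dots,v_{m-1},d_m\rangle$. By \ref{homog} and the claim,
downward induction on $l$ shows that
$\langle d_0,v_0,\dots,d_l\rangle\in\cS_z$. So some condition with skeleton
$\langle d_0\rangle$ forces $\dot x=z$. It has a common direct extension with
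$p$. \QED

\begin{lemma}
\label{factor}
Let $p=p'\conc p''\in\R(\lambda,w)$, where $p'$ ends at $v\ne w$. Let $\dot x$
name a function from $\kappa_v^+$ to $\kappa_v^{++}$. Then there are
$q''\le^*p''$ and an $\R(\lambda,v)$-name $\dot y$ such that
$p'\conc q''\Vdash\dot x=\dot y$.
\end{lemma}

\Proof We remove the blocks of $p''$ one at a time from the top. Let $v'$ be
the node preceding $w$ in $p$. Factor the forcing below $p$ as
${\mathbb L}\times{\mathbb T}$, where ${\mathbb T}$ is $\R(\kappa_{v'}^{++},w)$
below the last block.

Work in the extension by ${\mathbb T}$. For each skeleton $s$ of ${\mathbb L}$
and each $\zeta<\kappa_v^+$, choose if possible a pair $(r,z)$ such that
$r\in{\mathbb L}$ has skeleton $s$ and forces $\dot x(\zeta)=z$. By {\bf (a)},
for each $\zeta$ the chosen conditions are predense in ${\mathbb L}$. There are
at most $\kappa_{v'}^+$ choices, and they all lie in a fixed $V_\delta$,
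$\delta<\kappa_w$. By \ref{prikry}, a direct extension of the last block
decides all of them. It therefore forces $\dot x$ to equal an
${\mathbb L}$-name from $V$. If $v'\ne v$, repeat with this name. \QED

\begin{lemma}
\label{bound}
Let $\ell_w>0$ and $e\in\{1,2\}$. Let $\dot t$ be an $\R(\lambda,w)$-name for a
function which assigns an ordinal below $\kappa_v^{+e}$ to each node $v\ne w$
occurring in the generic filter. Then it is forced that there is $b\in V$, with
$b(v)<\kappa_v^{+e}$ for all $v\in W_{\kappa_w}$, such that $\dot t(v)<b(v)$
for all these nodes with $\kappa_v$ large enough.
\end{lemma}

\Proof Let $p=p'\conc\langle(w,c,\pi)\rangle$, and assume that every node in
the set of $\pi$ can be inserted. For such $v$ put
$p_v=p'\conc\langle(v,c,\pi\rest v)\rangle$. Let $D_v$ be the set of $d$ such
that, for some promise $\pi'$ and some $\beta<\kappa_v^{+e}$,
\[p_v\conc\langle(w,d,\pi')\rangle\Vdash\dot t(v)<\beta.\]
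It is dense open, by \ref{factor} and the $\kappa_v^+$-cc of $\R(\lambda,v)$.
By (K2) there is a promise $(A,h)\le\pi$ with $h(v)\in D_v$ for $v\in A$. Let
$\pi^v$ and $b(v)$ witness this. Take $\pi^*\le(A,h)$ diagonal for the $\pi^v$.
Any extension of $p'\conc\langle(w,c,\pi^*)\rangle$ having a node $v\ne w$
above $p'$ follows $p_v\conc\langle(w,h(v),\pi^v)\rangle$. So do all its
extensions, and hence it forces $\dot t(v)<b(v)$. \QED

\begin{lemma}
\label{regular}
If $\kappa=\kappa_w$ and $\ell_w=\kappa^+$, then $\R(\lambda,w)$ preserves the
regularity of $\kappa$.
\end{lemma}

\Proof Let $p$ be a condition, $\delta<\kappa$, and $\dot f$ a name for a
function from $\delta$ to $\kappa$. For $i<\delta$ let $\cS^0_i$ be the set of
skeletons of conditions which decide $\dot f(i)$, and put
$\cS^{n+1}_i=(\cS^n_i)'$.

For $s\in\cS^0_i$ fix a witness $q_{s,i}$. Let $\pi_{s,i}$ be its last promise
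and $z_{s,i}$ the value it decides. For $s\in\cS^{n+1}_i$ fix witnesses
$\xi_{s,i,n}$ and $h_{s,i,n}$, and let
\[X_{s,i,n}=\{v:s\conc\langle v,h_{s,i,n}(v)\rangle\in\cS^n_i\}
\in U^w_{\xi_{s,i,n}}.\]
There are only $\kappa$ many triples, so all $\xi_{s,i,n}$ are below some
$\xi^*<\kappa^+$.

Let $(A,h)$ be as in \ref{homog} for the $\cS^n_i$, with $\kappa_v>\delta$ for
$v\in A$. Given $i$ and a condition $t\conc\langle(w,c,(A,h))\rangle$, extend
it to decide $\dot f(i)$. Then delete the new nodes above $t$ one at a time
from the top, using \ref{homog}. We obtain $t'\le t$ (empty if $t$ is) and
$c'\supseteq c$ such that the skeleton of $t'\conc\langle(w,c',(A,h))\rangle$
is in $\bigcup_n\cS^n_i$. Fix a function $(t,c,i)\mapsto(t',c')$ of this kind.

Let $q\le^*p$ have its last promise diagonal for the $\pi_{s,i}$. For
$U^w_{\xi^*}$-almost all $v$ the following hold:
\begin{itemize}
\item $\kappa_v>\delta$, and $v$ can be inserted in the last block of $q$;
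\item $V_{\kappa_v}$ is closed under $(t,c,i)\mapsto(t',c')$ and
$(s,i)\mapsto z_{s,i}$;
\item whenever $s\in\cS^{n+1}_i\cap V_{\kappa_v}$, we have
$h_{s,i,n}\rest W_{\kappa_v}\in K_v$, and $X_{s,i,n}\cap W_{\kappa_v}$ is in a
measure of $v$.
\end{itemize}
Insert such a $v$. We show that the resulting condition forces
$\rng(\dot f)\subseteq\kappa_v$.

Let $i<\delta$, and let $r=t\conc\langle(v,c,\pi)\rangle\conc r''$ be an
extension. Replacing $(t,c)$ by $(t',c')$, we may assume that the skeleton $s$
of $t\conc\langle(v,c,\pi)\rangle$ is in some $\cS^n_i$. If $n>0$, strengthen
$\pi$ so that its function extends $h_{s,i,n-1}$ on its set, and insert a
member of $X_{s,i,n-1}$ just before $v$. The new skeleton up to $v$ is in
$\cS^{n-1}_i$. After $n$ steps we have $s\in\cS^0_i\cap V_{\kappa_v}$. By
diagonality $r$ now follows $q_{s,i}$. So some extension of $r$ forces
$\dot f(i)=z_{s,i}<\kappa_v$. \QED

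\section{The main result}

Let $V$ and $\kappa$ be as in \ref{prep}, and let $u$ be as in \ref{nodes}(3).
Let $G$ be generic for $\R(\omega_1,u)$. The {\em nodes of $G$} are the nodes
$v\ne u$ occurring in its conditions. Let $C$ be the set of their $\kappa_v$;
distinct nodes of $G$ have distinct $\kappa_v$. For a node $v$ of $G$, let
$G_v$ be the induced generic filter on $\R(\omega_1,v)$. For $\nu\in C$ the
symbols $\nu^+,\nu^{++}$ are computed in $V$; the next proposition shows that
this makes no difference.

\begin{proposition}
\label{cardinals}
In $V[G]$:
\begin{enumerate}
\item $C$ is a club of $\kappa$. For a node $w$ of $G$, $\kappa_w$ is a limit
point of $C$ if and only if $\ell_w>0$. In that case each set in $\F_w$
contains all sufficiently high nodes of $G$ below $w$.
\item CH holds. The cardinals in $(\aleph_1,\kappa)$ are the limit points of
$C$ and the ordinals $\nu^+,\nu^{++}$ for $\nu\in C$. Also
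$2^{|\nu|}\le\nu^{++}$ for $\nu\in C$.
\item The limit points of $C$ are strong limit cardinals, and $\kappa$ is
inaccessible.
\end{enumerate}
\end{proposition}

\Proof 1) The set of a promise at $w$ can be shrunk into any member of $\F_w$.
If $\ell_w=0$ it can be made empty. If $\ell_w>0$, arbitrarily high nodes can
be inserted below $w$. This gives everything except that $C$ is closed. If
$\delta<\kappa$ is not $\kappa_v$ for a node $v$ of a given condition, remove
all $v$ with $\kappa_v\le\delta$ from the promise of the first block above
$\delta$. The result forces that $\delta$ is not a limit point of $C$.

2) Let $\nu=\kappa_v\in C$. By \ref{factor}, every function from $\nu^+$ to
$\nu^{++}$ lies in $V[G_v]$. This is a $\nu^+$-cc extension by a forcing of
size $\le\nu^{++}$. So $\nu^+$ and $\nu^{++}$ remain cardinals, and
$2^{|\nu|}\le\nu^{++}$. The block of the next node adds a map of $\nu^{++}$
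onto the next point of $C$. Likewise $\min(C)$ is collapsed to $\omega_1$. No
reals are added: by \ref{factor} a name for a real reduces to the first block,
and \ref{prikry} then decides it.

3) Use (2) and \ref{regular}. \QED

Let $\kappa^*\le\kappa$ be the first inaccessible cardinal of $V[G]$, and let
$V^*$ be $V_{\kappa^*}$ as computed in $V[G]$. It is a model of ZFC + CH. Each
of its uncountable limit cardinals is a limit point of $C$, and is strong limit
and singular.

\begin{proposition}
\label{verify}
In $V^*$, every singular cardinal $\mu$ satisfies Hypothesis \ref{hyp}, with
$C\cap\mu$ in place of $C$. Moreover $2^\mu=\mu^{++}$.
\end{proposition}

\Proof Let $\mu=\kappa_w$, where $w$ is a node of $G$. Then $0<\ell_w<\mu^+$,
and $\mu$ is prepared in $V$. Let $f_\alpha$ be the canonical functions of $V$
at $\mu$, restricted to $C\cap\mu$. We identify $\nu\in C\cap\mu$ with its
node. By \ref{cardinals}(1), a statement of $V$ which holds on a set in $\F_w$
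holds at all large $\nu\in C\cap\mu$. By \ref{factor}, functions from $\mu^+$
to $\mu^{++}$ lie in the $\mu^+$-cc extension $V[G_w]$. In particular
\ref{bound} applies to all members of $\prod_\nu\nu^+$ and $\prod_\nu\nu^{++}$.

(H1): The $f_\alpha$ are $<^*$-increasing. Given $t\in\prod_\nu\nu^+$, take
$b\in V$ from \ref{bound}. In each of the at most $\mu$ ultrapowers by measures
of $w$, the function $b$ represents an ordinal below $\mu^+$. If $\alpha<\mu^+$
exceeds them all, then $t<^*f_\alpha$.

(H2): Given $\mu^+$ members of $\prod_\nu\nu^{++}$, choose a bound in $V$ for
each by \ref{bound}. By (P1) these bounds come from a set of size $\mu^{++}$ in
$V$. So by the chain condition they are all among the terms of a sequence
$\langle b_\alpha:\alpha<\mu^+\rangle\in V$ with
$b_\alpha(v)<\kappa_v^{++}$. Let $F$ represent this sequence as in
\ref{nodes}(1). Then $v\mapsto\sup(\rng(F(v))\cap\kappa_v^{++})+1$ bounds every
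$b_\alpha$ almost everywhere, and its values are below $\kappa_v^{++}$.

(H3): Every $\nu\in C$ satisfies (P2) in $V$.

(H4): By the chain condition, $\varphi$ is bounded pointwise by some
$\varphi':\mu^+\to\mu^+$ in $V$. Apply (P3) to $F_\alpha=f_{\varphi'(\alpha)}$.
Let $\varphi_\nu(\zeta)$ be $F(\nu,\zeta)$ if this is an ordinal below $\nu^+$,
and $0$ otherwise.

(H5): Let $S=\{\alpha<\mu^+:\cf^V(\alpha)=\varrho\}$ and choose the $e_\alpha$
in $V$. The set $S$ remains stationary by the chain condition. Clause (i) holds
because $\mu$ is inaccessible in $V$. Clause (ii) holds by \L o\'s's theorem,
since $f_\gamma$ represents $\gamma$ for every measure of $w$.

Finally, $2^\mu\le\mu^{++}$ by \ref{cardinals}(2), and $2^\mu>\mu^+$ by (H2).
\QED

\begin{theorem}
\label{main}
If ZFC is consistent with a supercompact cardinal, then it is consistent with
the conjunction of the following:
\begin{enumerate}
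\item CH holds, and every singular cardinal $\mu$ is strong limit with
$2^\mu=\mu^{++}$;
\item $\Al(\lambda,\theta)$ holds for all infinite $\theta$ and all regular
$\lambda>2^\theta$;
\item every Boolean algebra $\ba$ is $\lambda$-Knaster for all regular
$\lambda>2^{\cel(\ba)}$.
\end{enumerate}
\end{theorem}

\Proof Work in $V^*$, where (1) has been shown. Let $\lambda>2^\theta$ be
regular, and for (3) let $\cel(\ba)=\theta$. If $|\alpha|^\theta<\lambda$ for
all $\alpha<\lambda$, use \ref{measure}(1) and
$\lambda\to(\lambda,\theta^+)^2$.

Otherwise let $\mu<\lambda$ be the least cardinal with $\mu^\theta\ge\lambda$.
Then $\mu>2^\theta$, and $|\alpha|^\theta<\mu$ for all $\alpha<\mu$. Since
$\mu^\theta>\mu$, it follows that $\cf(\mu)\le\theta$. So $\mu$ is singular and
$\lambda\le2^\mu$, that is, $\lambda\in\{\mu^+,\mu^{++}\}$. By \ref{verify} and
\ref{criterion} we have $\Sep(\lambda,\mu)$. By \ref{sepal},
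$\Al(\lambda,\theta')$ holds for every $\theta'<\mu$, which gives (2). As
$2^{2^\theta}<\mu$, we get (3) from \ref{knaster}. \QED

\begin{conclusion}
\label{answers}
In the model of \ref{main}, the inequality $(*)$ holds for all Boolean algebras
and all topological spaces. There, Problem \ref{problems}(A) has a negative
answer, (B) has a positive answer for all $\mu$ simultaneously, and (C) has a
positive answer. So, relative to a supercompact cardinal, (A) is independent of
ZFC.
\end{conclusion}

\Proof For $(*)$, apply \ref{main}(3) to $\ba_2$ with
$\lambda=(\cel(\ba_1)+2^{\cel(\ba_2)})^+$. For spaces, use the algebras of
regular open sets. If $\mu$ is singular and $\cel(\ba_2)<\mu$, then
$2^{\cel(\ba_2)}<\mu$; this gives (A) and (B). An $\aleph_1$-Knaster algebra is
ccc, so by CH it is $\lambda$-Knaster for all regular $\lambda\ge\aleph_2$.
Under GCH the answer to (A) is positive by \cite[4.4]{Sh575}. \QED

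\begin{theorem}
\label{fremlin}
If ZFC is consistent with a supercompact cardinal, then it is consistent that
every regular uncountable cardinal is a precaliber of measure algebras.
\end{theorem}

\Proof Add to $V^*$ a random point $R\in{}^J2$, where $|J|=\aleph_2$. Then
$2^{\aleph_0}=\aleph_2$.

Let $\lambda>\aleph_2$ be regular. By \ref{measure}(2) it is enough to see that
$\Al(\lambda,\aleph_0)$ persists. Let $y_\alpha$ ($\alpha<\lambda$) be
$\omega$-sequences of ordinals. By the ccc there is a sequence
$\langle z_\alpha:\alpha<\lambda\rangle\in V^*$ of such sequences with
$y_\alpha=z_\alpha\circ e_\alpha$ for some $e_\alpha\in{}^\omega\omega$. Align
$\lambda$ many $z_\alpha$ in $V^*$. Among these, $\lambda$ many have the same
$e_\alpha$, and the corresponding $y_\alpha$ are aligned.

For $\lambda\in\{\aleph_1,\aleph_2\}$ we recall the standard argument. It
suffices to consider $\lambda$ non-null Baire subsets of ${}^{\omega_2}2$. Each
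has a code which depends on countably many coordinates of $R$. So there is
$J'\in V^*$, $J'\subseteq J$, with $|J\setminus J'|=\aleph_2$, such that
$\lambda$ of the sets are coded in $V'=V^*[R\rest J']$. (For $\lambda=\aleph_2$,
write $J$ as an increasing union of $\aleph_1$ sets with complements of size
$\aleph_2$.) The rest of $R$ gives independent points $x_n\in{}^{\omega_2}2$
($n<\omega$), random over $V'$. Each non-null set coded in $V'$ contains some
$x_n$, so $\lambda$ of our sets contain the same $x_n$. As $x_n$ avoids the
null sets coded in $V'$, any finitely many of them have non-null intersection.
\QED

\section{Concluding remarks}

\begin{remark}
{\em
Some large cardinal hypothesis is necessary. By \cite[4.4]{Sh575}, $(*)$
implies $2^\mu>\mu^+$ for every strong limit singular $\mu$. By \cite{Gi91},
already one such $\mu$ has the consistency strength of a measurable $\kappa$
with $o(\kappa)=\kappa^{++}$. We have not tried to weaken supercompactness.
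}
\end{remark}

In our models GCH fails at every singular cardinal, so the following form of
\ref{problems}(B) is not touched.

\begin{problem}
Is it consistent with GCH that the free product of a ccc algebra and an
$\aleph_{\omega+1}$-cc algebra is always $\aleph_{\omega+1}$-cc?
\end{problem}

For arbitrary algebras we obtained only pairwise meeting subfamilies.

\begin{problem}
Is it consistent that every regular $\lambda>2^{\cel(\ba)}$ is a precaliber of
$\ba$, for every Boolean algebra $\ba$?
\end{problem}

\end{document}
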